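\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2cm]{geometry}

\newcommand{\id}{\mathrm{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\qTr}{\operatorname{qTr}}
\newcommand{\qtr}{\operatorname{qtr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\HS}{\operatorname{HS}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Cred}{C^*_r(\G)}
\newcommand{\PAPh}{$\mathrm{PAP}_h$}
\def\N{\mathbb{N}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\G{\mathbb{G}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cX{\mathcal{X}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Free boundary states and $C^*$-simplicity of discrete quantum groups}
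\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a discrete quantum group $\G$ has a strongly $C^*$-faithful boundary action if and only if the reduced crossed product of its Furstenberg boundary is simple, if and only if the same holds for every unital $\G$-simple $C^*$-algebra. When $\G$ is unimodular, these conditions are equivalent to $C^*$-simplicity and to Powers' averaging property. This gives the converse of a theorem of Anderson-Sackaney and Vergnioux. We then establish all these properties for every non-amenable free orthogonal quantum group $\F O_F$, and for the duals of all non-coamenable quantum automorphism groups of $\delta$-forms, including $S_5^+$, $S_6^+$ and $S_7^+$. In particular their von Neumann algebras are factors.
\end{abstract}

\maketitle

\section{Introduction}

The simplicity of the reduced $C^*$-algebra of a discrete group $G$ is now well understood. By Kalantar and Kennedy \cite{KK17}, it holds exactly when $G$ has a topologically free boundary action. By Haagerup \cite{H16} and Kennedy \cite{K20}, it holds exactly when $G$ has the averaging property (PAP) which Powers found for free groups \cite{P75}. It is also equivalent to the simplicity of the reduced crossed products of all unital $G$-simple $C^*$-algebras \cite{BKKO17}.

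For a discrete quantum group $\G$, boundary actions and the Furstenberg boundary $C(\partial_F\G)$ were introduced in \cite{KKSV22}. That paper also relates $C^*$-simplicity to the simplicity of boundary crossed products. Anderson-Sackaney and Vergnioux \cite{ASV24} then defined a quantum PAP, a stronger version \PAPh, and strongly $C^*$-faithful actions, which replace topologically free ones. (A different notion of freeness is studied in \cite{S26}.) Their main theorem is the chain of implications
\[
\text{strongly $C^*$-faithful boundary action}\ \implies\ \text{PAP}\ \implies\ \text{$C^*$-simplicity},
\]
and they verify its hypothesis for the free unitary quantum groups $\F U_F$ with $F$ of size at least $3$. As far as we know, neither implication has been reversed since.

\bigskip

Our first result identifies the exact content of their hypothesis, and reverses both implications in the unimodular case. We call a state on a $\G$-$C^*$-algebra \emph{free} if it vanishes on the operators which implement a part of the action in an inner way, see Definition~\ref{def free}.

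\medskip\noindent{\bf Theorem~\ref{thm main}.} {\em For any discrete quantum group $\G$ the following are equivalent:
\begin{enumerate}
\item $\G$ has a boundary on which it acts strongly $C^*$-faithfully;
\item $C(\partial_F\G)$ has a free state;
\item $C\rtimes_r\G$ is simple for every unital $\G$-simple $C^*$-algebra $C$;
\item $C(\partial_F\G)\rtimes_r\G$ is simple.
\end{enumerate}
If $\G$ is unimodular, they are also equivalent to each of:
\begin{enumerate}\setcounter{enumi}{4}
\item $\G$ has the PAP;
\item $\G$ is $C^*$-simple.
\end{enumerate}}\medskip

No exactness or countability is assumed. We do not know whether (5) or (6) implies (1) for non-unimodular $\G$.

The main step is $(4)\Rightarrow(2)$. Classically one uses that the stabilizers $G_x$ of points of the Furstenberg boundary are amenable, so that the representations $\ell^2(G/G_x)$ are tempered \cite{BKKO17}. In the quantum case there are no points and no stabilizers. We show instead that the \emph{reduced} crossed product $C(\partial_F\G)\rtimes_r\G$ acts on the standard form of the bidual of $C(\partial_F\G)$.

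\bigskip

Our second result concerns examples. Banica proved that $\F U_F$ is always $C^*$-simple \cite{B97}. For the free orthogonal quantum groups $\F O_F$, Vaes and Vergnioux proved $C^*$-simplicity when $\|F\|^8\leq\frac38\Tr(FF^*)$, and factoriality under a weaker restriction of the same kind \cite{VV07}. For the quantum automorphism group $\Aut^+(D,\psi)$ of a finite-dimensional $C^*$-algebra, Brannan proved both when $\psi$ is the canonical trace and $\dim D\geq 8$ \cite{Br13}. To our knowledge the general cases have remained open, including that of the quantum permutation groups $S_N^+$ with $N=5,6,7$. We remove all these restrictions.

\medskip\noindent{\bf Theorem~\ref{thm TL}.} {\em Let $\G$ be either $\F O_F$, with $F\in GL_N(\C)$, $F\bar F=\pm1$ and $N\geq3$, or the dual of $\Aut^+(D,\psi)$, with $\psi$ a $\delta$-form and $\dim D\geq5$. Then $\G$ has the \PAPh{} and satisfies conditions (1)--(6) above. The Haar state is the only $\sigma$-KMS state of $\Cred$, and $\Cred''$ is a factor.}\medskip

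The bounds are optimal, since for $N=2$ or $\dim D\leq4$ the quantum group $\G$ is amenable. The proof does not use rapid decay. It factors the corepresentations of $\G$ through those of $SU_q(2)$ and studies a transfer operator on the link algebra of \cite{BDV06}.

\bigskip

Section 2 fixes notation and states the results that we quote. Section 3 introduces free states and proves the first theorem. Section 4 proves the second one.

\section{Preliminaries}

\subsection{Discrete quantum groups}

We follow the conventions of \cite{ASV24}. We write $L=\ell^\infty(\G)=\prod_{v}B(H_v)$, where $v$ runs over the irreducible corepresentations. Corepresentations $w\in B(H_w)\otimes\Cred$ are unitary and finite-dimensional, and their coefficients span $\C[\G]$. We denote by $Q_w$ the modular matrix, and put
\[
d_w=\Tr Q_w,\qquad \qTr_w=\Tr(Q_w\,\cdot\,),\qquad \qtr_w=d_w^{-1}\qTr_w,\qquad \qtr'_w=d_w^{-1}\Tr(Q_w^{-1}\,\cdot\,).
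\]
Coefficients $w_{ab}$ are always taken in an orthonormal basis $(e_a)$ with $Q_we_a=Q_ae_a$. The conjugate corepresentation is then $\bar w_{ab}=(Q_a/Q_b)^{1/2}w_{ab}^*$, and $Q_{\bar w}=Q_w^{-1}$. The Haar state satisfies $h(w_{ab}x)=Q_aQ_b\,h(xw_{ab})$, and $\sigma$ is its modular group. Together with the unitarity of $\bar w$, this gives
\begin{equation}\label{eq twisted}
(\id\otimes h)\big(w^*(Q_w^2\otimes x)w\big)=h(x)1\qquad(x\in\Cred).
\end{equation}
In any $*$-algebra containing $\C[\G]$ we put $\ad_w(x)=w^*(1\otimes x)w$. By the definition of $\bar w$,
\begin{equation}\label{eq conj}
\sum\nolimits_b Q_b\,w_{bc}\,x\,w_{ba}^*=(Q_cQ_a)^{1/2}\ad_{\bar w}(x)_{ca}.
\end{equation}

Let $(M,K,J,K_+)$ be a standard form \cite{H75}. Then $B(H_w)\otimes M$ acts standardly on the space $\HS(H_w)\otimes K$ of matrices $\Xi=(\Xi_{ab})$ with entries in $K$. If $\Xi$ is in the positive cone, then
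\begin{equation}\label{eq cone}
J\Xi_{ab}=\Xi_{ba}\qquad\text{and}\qquad\sum\nolimits_{a,b}T_a^*\,JT_b^*J\,\Xi_{ab}\in K_+\quad\text{for all }T_a\in M.
\end{equation}
We say that a unital $*$-representation of $\C[\G]$ on $K$ is \emph{positive} if, for all $w$ and all $\xi\in K_+$, the vector
\[
V_w\xi=w^*(Q_w^{1/2}\otimes\xi),\qquad (V_w\xi)_{ab}=Q_b^{1/2}w_{ba}^*\xi,
\]
lies in the positive cone. Since $K_+$ spans $K$, the first part of \eqref{eq cone} then gives
\begin{equation}\label{eq J}
Jw_{ab}^*J=(Q_b/Q_a)^{1/2}w_{ba}^*=\bar w_{ba}.
\end{equation}
These are properties of Vaes' unitary implementation of an action \cite{V01}. We only need the following explicit case.

Let $(H,\Lambda)$ be the GNS construction of the left Haar weight $\sum_vd_v\qTr_v$. We identify $H$ with $\bigoplus_v\HS(H_v)$ through $\Lambda(g)=g\,d^{1/2}Q^{1/2}$, where $d=(d_v)_v$ and $Q=(Q_v)_v$. This is a standard form of $L$. The multiplicative unitary $W=\bigoplus_v v$ is given by $W^*(\Lambda(f)\otimes\Lambda(g))=(\Lambda\otimes\Lambda)(\Delta(g)(f\otimes1))$. It defines the regular representation $\Cred\subset B(H)$, and $\Delta(f)=W^*(1\otimes f)W$.

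\begin{lem}\label{lem regular}
The regular representation is positive.
\end{lem}

\begin{proof}
We may assume that $w$ is irreducible, with central projection $p_w\in L$, and that $\xi\in H_+$ is finitely supported. Apply the formula for $W^*$ to $f=d_w^{-1/2}p_w$ and $g=\xi Q^{-1/2}d^{-1/2}$. As $\Delta(Q)=Q\otimes Q$, we get $V_w\xi=(p_w\otimes d^{1/2})\Delta(d^{-1/2}\xi)$. This is a product of two commuting positive operators.
\end{proof}

In particular $x\mapsto Jx^*J$ restricts to an anti-automorphism $\hat R$ of $\Cred$, with $\hat R(w_{ab})=\bar w_{ba}$.

\subsection{Actions and boundaries}

All $\G$-$C^*$-algebras $(C,\alpha)$ are unital, and $\alpha_w:C\to B(H_w)\otimes C$ is the component of $\alpha$ at $w$. We say that $C$ is \emph{$\G$-simple} if it has no non-trivial closed ideal $\cJ$ with $\alpha_w(\cJ)\subset B(H_w)\otimes\cJ$ for all $w$.

If $C\subset B(H_0)$, the crossed product $C\rtimes_r\G\subset B(H\otimes H_0)$ is the closed span of $(\Cred\otimes1)\alpha(C)$. We regard $C$ and $\Cred$ as subalgebras of it, so that $\alpha_w=\ad_w$ on $C$. The canonical conditional expectation $E_0(xc)=E_0(cx)=h(x)c$ is faithful. Any $C^*$-algebra containing a unital image of $\Cred$ is given the action $\ad$.

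\begin{lem}\label{lem ideal}
If $C$ is $\G$-simple, every non-zero closed ideal $\cJ\subset C\rtimes_r\G$ contains an element $y$ with $E_0(y)=1$.
\end{lem}

\begin{proof}
The set $E_0(\cJ)$ is a non-zero ideal of $C$. Checking on $y=xc$ with \eqref{eq twisted}, we find $\alpha_w(E_0(y))=(\id\otimes E_0)(w^*(Q_w^2\otimes y)w)$ for all $y$. Hence $E_0(\cJ)$ is invariant. It is therefore dense, and so it contains $1$.
\end{proof}

A $\G$-$C^*$-algebra is a \emph{$\G$-boundary} if every equivariant unital completely positive (ucp) map defined on it is completely isometric. In particular boundaries are $\G$-simple. We use two properties of the universal boundary $B=C(\partial_F\G)$ \cite[Section 4]{KKSV22}. It is \emph{$\G$-injective}: equivariant ucp maps into $B$ extend along equivariant unital inclusions. It is \emph{rigid}: the identity is the only equivariant ucp map $B\to B$.

Fix a state $\nu$ on $B$ and let $\iota=(\id\otimes\nu)\alpha:B\to L$, an equivariant ucp map. Let $\Phi$ be an equivariant ucp map into $B$, defined on a $\G$-$C^*$-algebra containing $L$. By rigidity $\Phi\iota=\id$. The Schwarz inequalities
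\[
b^*b\leq\Phi(\iota(b)^*\iota(b))\leq\Phi\iota(b^*b)=b^*b
\]
then show that $\iota(B)$ is in the multiplicative domain of $\Phi$:
\begin{equation}\label{eq bimod}
\Phi(\iota(b)\,y\,\iota(b'))=b\,\Phi(y)\,b'.
\end{equation}
Such a map $\Phi$ exists on $L$, so $B$ is an injective $C^*$-algebra.

We now recall the notions of \cite{ASV24}. For a finitely supported state $f$ on $L$ and $x\in\Cred$, let $x*f=(f\otimes\id)\ad(x)$. The \emph{PAP} means that $\inf_f\|x*f-h(x)1\|=0$ for all $x=x^*$. The \emph{\PAPh} is the same condition with $f$ restricted to the states such that $h(\,\cdot*f)=h$. The states $\qtr_w$ are of this kind.

An action on $C$ is \emph{strongly $C^*$-faithful} if, for every $\eta>0$ and every $w$ with $1\not\subset w$, there exist $k$ and $b\in M_k(C)_+$ with $\|b\|=1$ and $\|(1\otimes b)\alpha_w(b)\|\leq\eta$. Here $\alpha_w$ also denotes its amplification. We quote the following results of \cite{ASV24}.
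\begin{itemize}
\item[(A)] The last inequality can be replaced in the definition by $\|1\otimes b+\alpha_w(b)\|\leq1+\eta$ (Proposition 4.16).
\item[(B)] If the action on some boundary is strongly $C^*$-faithful, so is the action on $C(\partial_F\G)$, and $\G$ has the PAP (Corollaries 4.19 and 4.21).
\item[(C)] The PAP implies $C^*$-simplicity. The \PAPh{} implies moreover that $h$ is the only $\sigma$-KMS state (Proposition 3.9).
\end{itemize}

\section{Free states and simplicity of crossed products}

\subsection{Free states and strong $C^*$-faithfulness}

For a $\G$-$C^*$-algebra $C$ and a corepresentation $w$, consider the space of columns
\[
\cX_w(C)=\{T\in H_w\otimes C : \alpha_w(c)T=Tc\text{ for all }c\in C\}.
\]
The action is free in the sense of \cite{ASV24} when $\cX_w(C)=0$ for all $w\not\supset1$. It is shown there that this never happens for $C(\partial_F\G)$ if $\G$ is not unimodular. We use a weaker condition.

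\begin{defn}\label{def free}
A state $\varphi$ on $C$ is {\bf free} if $(\id\otimes\varphi)(T)=0$ for all $T\in\cX_w(C)$ and all $w\not\supset1$.
\end{defn}

For a group acting on a compact space, a free state is a probability measure which vanishes on the interior of the fixed point set of every $s\neq e$. The converse direction in the next proposition is inspired by Kishimoto's use of numerical ranges in \cite{Ki81}. The matrix amplification in the definition of strong $C^*$-faithfulness provides the convexity we need.

\begin{prop}\label{prop faithful}
If the action of $\G$ on $C$ is strongly $C^*$-faithful, then $C$ has a free state. The converse holds if $C$ is an injective $C^*$-algebra.
\end{prop}

\begin{proof}
Given $w$ and $\eta$, take $b$ as in the definition and a state $\psi$ on $M_k(C)$ with $\psi(b)=1$. For $T\in\cX_w(C)$ we have
\[
(\id\otimes\psi)(T)=(\id\otimes\psi)((1\otimes b)Tb)=(\id\otimes\psi)((1\otimes b)\alpha_w(b)T),
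\]
which has norm at most $\eta\|T\|$. Let $w$ increase and $\eta\to0$. Any weak$^*$ cluster point of the states $\psi|_C$ is free.

Suppose now that the action is not strongly $C^*$-faithful. By (A) there are $w\not\supset1$ and $\eta>0$ such that $\|1\otimes b+\alpha_w(b)\|>1+\eta$ for all $k$ and all $b\in M_k(C)_+$ of norm one. For an irreducible representation $\pi$ of $C$, let $\mathcal K_\pi$ be the set of contractions $X\in B(H_w\otimes H_\pi)$ such that $(\id\otimes\pi)\alpha_w(c)X=X(1\otimes\pi(c))$ for all $c\in C$. It is convex and weak$^*$ compact. Put $t(X)=\sum_aX_{aa}\in B(H_\pi)$. We claim that
\begin{equation}\label{eq claim}
\max_{X\in\mathcal K_\pi}\operatorname{Re}\Tr(\rho\,t(X))\geq\eta\quad\text{for every finite rank density matrix $\rho$ on $H_\pi$.}
\end{equation}

Choose a unit vector $\xi\in\C^k\otimes H_\pi$ whose reduced density on $H_\pi$ is $\rho$. It defines a pure state $\psi$ of $M_k(C)$ through $\pi_k=\id\otimes\pi$. The support $e\in M_k(C)^{**}$ of $\psi$ is a minimal projection. It is the limit of a decreasing net of positive elements $b_i\in M_k(C)$ of norm one: take $b_i=1-a_i$, where $(a_i)$ is an increasing approximate unit of the hereditary kernel of $\psi$.

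The sets of states $\chi$ of $B(H_w)\otimes M_k(C)$ with $\chi(1\otimes b_i+\alpha_w(b_i))\geq1+\eta$ are compact, non-empty and decreasing. A state in their intersection shows that $\|1\otimes e+\alpha_w^{**}(e)\|\geq1+\eta$. Two projections always satisfy $\|e_1+e_2\|\leq1+\|e_1e_2\|$. Hence $\|(1\otimes e)\alpha_w^{**}(e)\|\geq\eta$.

This product is dominated by the central support of $1\otimes e$, so its norm can be computed in $\id\otimes\pi_k$. There $1\otimes e$ is the finite rank projection onto $H_w\otimes\C\xi$. Put $\pi'=(\id\otimes\pi_k)\alpha_w$. We obtain unit vectors $\zeta\in H_w$ and $\xi'$ with $\pi'(e)\xi'=\xi'$ and $(\zeta\otimes\xi\mid\xi')\geq\eta$. As $e$ is minimal, $\xi'$ represents $\psi$ in $\pi'$. So there is an isometric intertwiner from $\pi_k$ to $\pi'$ which maps $\xi$ to $\xi'$. It commutes with $M_k(\C)$, hence it is the amplification of an isometry $T:H_\pi\to H_w\otimes H_\pi$. Then $X=T(\zeta^*\otimes1)$ belongs to $\mathcal K_\pi$ and $\Tr(\rho\,t(X))=(\zeta\otimes\xi\mid\xi')$. This proves \eqref{eq claim}.

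By the minimax theorem there is a single $X_\pi\in\mathcal K_\pi$ with $\operatorname{Re}t(X_\pi)\geq\eta1$. Let $\pi$ run over the classes of irreducible representations, so that $C\subset\prod_\pi B(H_\pi)$. If $C$ is injective, there is a conditional expectation onto $C$. Applying it entrywise to $(X_\pi)_\pi$, we get $X\in B(H_w)\otimes C$ with columns in $\cX_w(C)$ and $\operatorname{Re}\sum_aX_{aa}\geq\eta1$. So no state of $C$ is free.
\end{proof}

\subsection{From free states to simplicity}

In the rest of this section $B=C(\partial_F\G)$. The idea of the next proof is to place the boundary in the commutant of the coefficient algebra.

\begin{prop}\label{prop simple}
If $B$ has a free state $\varphi$, then $C\rtimes_r\G$ is simple for every $\G$-simple $C$.
\end{prop}

\begin{proof}
Let $\cR=C\rtimes_r\G\subset B(H\otimes H_0)$, and let $J_0$ be an antiunitary involution of $H_0$. Consider the anti-automorphism $\theta(y)=(J\otimes J_0)y^*(J\otimes J_0)$ of $B(H\otimes H_0)$. It restricts to $\hat R$ on $\Cred$. Since $C$ sits in $L\bar\otimes B(H_0)$, the algebra $\theta(C)$ commutes with $L=L\otimes1$.

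Let $\cJ$ be a proper closed ideal of $\cR$. As $\theta(\cR)$ contains $\Cred$, the action $\ad$ restricts to $\theta(\cR)$ and passes to $\theta(\cR)/\theta(\cJ)$. By $\G$-injectivity there is an equivariant ucp map from this quotient to $B$. Compose it with the quotient map and extend the result to an equivariant ucp map $\Phi:B(H\otimes H_0)\to B$. Then $\chi=\varphi\circ\Phi\circ\theta$ is a state of $\cR$ which vanishes on $\cJ$.

Take $c\in C$ and $w\not\supset1$. The column $T=w^*(e_a\otimes\theta(c))$ satisfies $\ad_w(f)T=Tf$ for all $f\in L$. Apply $\id\otimes\Phi$ to this identity with $f=\iota(b)$. By \eqref{eq bimod} we get $(\id\otimes\Phi)(T)\in\cX_w(B)$, so $\varphi\Phi(w_{ab}^*\theta(c))=0$. But $\theta(cw_{ab})=\bar w_{ba}\theta(c)$ is a multiple of $w_{ab}^*\theta(c)$. Thus $\chi(cw_{ab})=0$, and therefore $\chi=\chi\circ E_0$. Lemma~\ref{lem ideal} now forces $\cJ=0$.
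\end{proof}

\subsection{The standard representation of the boundary crossed product}

Let $M=B^{**}$, in a standard form $(M,K,J,K_+)$. We still write $\alpha_w$ for the normal extension of $\alpha_w$ to $M$. For $\phi\in M_*^+$, let $\xi_\phi\in K_+$ be the vector which represents $\phi$.

When $\G$ is amenable we have $B=\C$, and the next proposition says that the counit is bounded on $\Cred$. This is Tomatsu's theorem \cite{T06}. Our proof combines Day's convexity argument with Groh's method of embedding a bidual into an ultrapower \cite{G84}. We use the following theorem of Raynaud \cite{R02}, see also \cite[Section 3]{AH14}. If a von Neumann algebra $L$ is in standard form $(L,H,J,H_+)$ and $\cU$ is an ultrafilter, then the weak closure of the ultrapower $L_\cU$ on $H_\cU$ has predual $(L_*)_\cU$, and it is in standard form with involution $J_\cU$ and cone $(H_+)_\cU$.

\begin{prop}\label{prop standard}
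There is a representation $\kappa$ of $B\rtimes_r\G$ on $K$ which extends the inclusion $B\subset M$ and whose restriction to $\C[\G]$ is positive.
\end{prop}

\begin{proof}
Step 1: an expectation from an ultrapower. Choose an equivariant ucp map $\Psi:L\to B$. Consider the following operations on $B^*$: the convolutions $\phi\mapsto(f\otimes\phi)\alpha_w$ with $f\in B(H_w)^*$, and the maps $\phi\mapsto\phi(b\,\cdot\,b')$ with $b,b'\in B$. They have counterparts on $L^*$, defined with $\ad_w$ and $\iota(b)$, $\iota(b')$. These are weak$^*$ continuous and preserve $L_*$. By equivariance and \eqref{eq bimod}, the contraction $\Psi^*:B^*\to L^*$ commutes with all these operations.

Let $V\subset B^*$ be finite-dimensional. Then $B(V,L_*)^{**}=B(V,L^*)$ isometrically \cite{D73}. So $\Psi^*|_V$ is a pointwise weak$^*$ limit of contractions $\theta:V\to L_*$. If $O$ is one of our operations and $\phi,O\phi\in V$, then $\theta(O\phi)-O\theta(\phi)$ tends to $0$ weakly in $L_*$. By Mazur's theorem, convex combinations of the maps $\theta$ make finitely many such differences small in norm.

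We thus obtain a net of contractions $\theta_i:V_i\to L_*$, with $V_i$ increasing to $B^*$, such that for all $\phi$ and $O$
\[
\theta_i(\phi)\to\phi\Psi\ \text{ weak}^*,\qquad\|\theta_i(O\phi)-O\theta_i(\phi)\|\to0.
\]
Let $\cU$ be a cofinal ultrafilter on the index set, and let $\tilde L$ be the weak closure of $L_\cU$ on $\tilde H=H_\cU$. We let $B(H)$ act diagonally on $\tilde H$, so that $\ad_w(\tilde L)\subset B(H_w)\otimes\tilde L$. The maps $\theta_i$ define a contraction $B^*\to(L_*)_\cU$. Its adjoint $E:\tilde L\to M$ is a normal unital contraction, hence it is positive. By construction
\begin{equation}\label{eq E}
(\id\otimes E)\ad_w=\alpha_wE,\qquad E(\iota(b)\,y\,\iota(b'))=b\,E(y)\,b'.
\end{equation}

Step 2: embedding of $K$. Let $e\in\tilde L$ be the support of $E$. For $b\in B$ we have $E(\iota(b)^*(1-e)\iota(b))=0$, so $(1-e)\iota(b)e=0$. Hence $e$ commutes with $\iota(B)$. Put $j(b)=e\iota(b)$. The positive element $j(b^*b)-j(b)^*j(b)$ of $e\tilde Le$ is killed by $E$, so it vanishes. Thus $j$ is a $*$-homomorphism. Its normal extension $j:M\to e\tilde Le$ satisfies $Ej=\id$, and $jE$ is a faithful normal conditional expectation of $e\tilde Le$ onto $j(M)$.

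As for any such expectation, $\xi_\phi\mapsto\xi_{\phi E}$ extends to an isometry $K\to e\tilde H$ which intertwines the action of $M$ with $j$. Its amplification to $\HS(H_w)\otimes K$ is the isometry associated in the same way with $\id\otimes E$. We regard $K$ as a subspace of $\tilde H$. It is then invariant under $\iota(b)$, which acts on it as $b$.

Step 3: invariance of $K$. Lemma~\ref{lem regular} and Raynaud's theorem, applied to $L$ and to $B(H_w)\otimes L$, show that the representation of $\C[\G]$ on $\tilde H$ is positive. Take $\xi=\xi_{\phi E}$ with $\phi\in M_*^+$. By \eqref{eq conj} and \eqref{eq E}, the functional on $B(H_w)\otimes\tilde L$ represented by $V_w\xi$ is
\[
y\mapsto\sum_{a,c}(Q_aQ_c)^{1/2}\,\phi E\big(\ad_{\bar w}(y_{ac})_{ac}\big)=\sum_{a,c}(Q_aQ_c)^{1/2}\,\phi\big(\alpha_{\bar w}(E(y_{ac}))_{ac}\big).
\]
It is therefore of the form $\psi\circ(\id\otimes E)$, with $\psi$ a normal positive functional on $B(H_w)\otimes M$. The representing vector in the positive cone is unique, so $V_w\xi=\xi_\psi\in\HS(H_w)\otimes K$. Hence $K$ is invariant under $\C[\G]$, and the representation of $\C[\G]$ on $K$ is positive.

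Step 4: boundedness. The slice map $\id\otimes\nu$ restricts to a ucp map $B\rtimes_r\G\to B(H)$, which sends $bx$ to $\iota(b)x$. Let $\kappa$ be its composition with the diagonal action on $\tilde H$ and the restriction to the invariant subspace $K$. Then $\kappa$ is ucp, and multiplicative on $B$ and on $\Cred$. So it is a representation.
\end{proof}

We omit $\kappa$ from the notation for coefficients of $w$ acting on $K$. By normality $\ad_w=\alpha_w$ on $M$. Hence a column $T\in H_w\otimes M$ belongs to $\cX_w(M)$ if and only if the entries of $wT$ lie in $M'=JMJ$. The point of the next lemma is that one can stay inside $B$ when passing between the two sides.

\begin{lem}\label{lem rotation}
For every $X\in\cX_w(B)$ there is $T\in\cX_w(B)$ such that $Q_a^{-1/2}JX_a^*J=\kappa\big(\sum_bw_{ab}T_b\big)$ for all $a$.
\end{lem}

\begin{proof}
The space $\cX=\cX_w(M)$ is a Hilbert module over the center $Z(M)$, with $\langle T,T'\rangle=\sum_aT_a^*T'_a$. It contains $\cX_w(B)=\cX\cap(H_w\otimes B)$ as a closed subspace. For $T\in\cX$ define $RT\in H_w\otimes M$ by
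\[
(wT)_a=Q_a^{-1/2}J(RT)_a^*J.
\]
We have to show that $R(\cX_w(B))\supset\cX_w(B)$. As $w$ is unitary, the linear map $R$ is bounded and bounded below. By \eqref{eq J},
\begin{equation}\label{eq R}
(RT)_a=\sum\nolimits_bQ_b^{1/2}\,(JT_b^*J)\,w_{ba}^*.
\end{equation}
The operators $JT_b^*J$ commute with $M$, and $w_{ba}^*x=\sum_c\alpha_w(x)_{ac}w_{bc}^*$ for $x\in M$. So \eqref{eq R} shows that $RT\in\cX$. It also shows that $R$ is $Z(M)$-linear, because $Jz^*J=z$ for central $z$.

For $\xi\in K_+$, formulas \eqref{eq R} and \eqref{eq cone} give
\[
\langle T,RT\rangle\,\xi=\sum\nolimits_{a,b}T_a^*\,JT_b^*J\,(V_w\xi)_{ab}\in K_+.
\]
Hence $\langle T,RT\rangle\geq0$. By polarization $R$ is self-adjoint, so it is a positive adjointable operator on $\cX$. Being bounded below, it is invertible.

Finally, apply \eqref{eq R} to $RT$ and use \eqref{eq conj}:
\[
(R^2T)_a=\sum_bQ_b\,(wT)_b\,w_{ba}^*=\sum_c(Q_cQ_a)^{1/2}\alpha_{\bar w}(T_c)_{ca}.
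\]
Thus $R^2$ preserves $\cX_w(B)$. So does $R^{-1}=(R^2)^{-1/2}$, which is a norm limit of polynomials in $R^2$.
\end{proof}

\subsection{The characterization}

\begin{thm}\label{thm main}
For any discrete quantum group $\G$, conditions (1)--(4) of the Introduction are equivalent, and they imply (5) and (6). If $\G$ is unimodular, all six conditions are equivalent.
\end{thm}

\begin{proof}
Since $B$ is injective, $(1)\Leftrightarrow(2)$ follows from (B) and Proposition~\ref{prop faithful}. The implication $(2)\Rightarrow(3)$ is Proposition~\ref{prop simple}, and $(3)\Rightarrow(4)$ holds because $B$ is $\G$-simple.

$(4)\Rightarrow(2)$. The representation $\kappa$ is faithful. So there is a state $\chi$ on $B(K)$ with $\chi\circ\kappa=\nu\circ E_0$. Define a state on $B$ by $\varphi(b)=\chi(Jb^*J)$. Let $w\not\supset1$ and $X\in\cX_w(B)$, and take $T$ as in Lemma~\ref{lem rotation}. Then
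\[
\varphi(X_a)=Q_a^{1/2}\sum\nolimits_bh(w_{ab})\,\nu(T_b)=0.
\]
Hence $\varphi$ is free.

The implications $(1)\Rightarrow(5)\Rightarrow(6)$ are (B) and (C). It remains to prove $(6)\Rightarrow(4)$ for unimodular $\G$. This step is not new (compare \cite[Section 6]{KKSV22}), and we recall the argument. Let $\cJ$ be a proper closed ideal of $B\rtimes_r\G$. The simple algebra $\Cred$ embeds in the quotient. By \eqref{eq twisted} the map $x\mapsto h(x)1\in B$ is equivariant, so it extends to an equivariant ucp map on the quotient. The induced map $B\rtimes_r\G\to B$ is the identity on $B$ by rigidity, hence it equals $E_0$. Thus $E_0$ vanishes on $\cJ$, and $\cJ=0$.
\end{proof}

\section{Free orthogonal quantum groups and quantum automorphism groups}

In this section $\G$ is one of the following quantum groups.
\begin{itemize}
\item $\G=\F O_F$, with $F\in GL_N(\C)$, $F\bar F=\pm1$ and $N\geq3$. We put $p=1$.
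\item $\G$ is the dual of $\Aut^+(D,\psi)$, where $\dim D\geq5$ and $\psi$ is a $\delta$-form. This means that $\psi$ is a faithful state for which the multiplication $m$ of $D$ satisfies $mm^*=\delta^2\id$. We put $p=2$. For $D=\C^N$ this is the dual of $S_N^+$.
\end{itemize}
The irreducible corepresentations $u^n\in B(H_n)\otimes\Cred$ are self-conjugate and labelled by $n\in p\N$. We have $\dim H_1=N$ in the first case and $\dim H_2=\dim D-1$ in the second. For some $q\in[-1,1]\setminus\{0\}$, the category of corepresentations is unitarily monoidally equivalent to the category of representations of $SU_q(2)$ if $p=1$, and of $SO_q(3)$ if $p=2$. Under this equivalence $u^n$ corresponds to the representation of spin $n/2$. See \cite{BDV06} for the first case and \cite{B02,DVV10} for the second. All labels $k,l,m,n,r$ of corepresentations below belong to $p\N$.

We regard $H_{m+k}$ as a subspace of $H_m\otimes H_k$, with orthogonal projection $P_{m+k}$. The matrix $Q_m\otimes Q_k$ commutes with $P_{m+k}$ and restricts to $Q_{m+k}$. The size assumptions enter only through the inequality
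\begin{equation}\label{eq gap}
|q|^p\|Q_p\|<1.
\end{equation}
To see it, put $\rho=\|Q_p\|\geq1$. The spectrum of $Q_p$ is invariant under inversion, with multiplicities, and $\dim H_p>p+1$. Hence
\[
|q|^p+|q|^{-p}+p-1=d_p\geq\rho+\rho^{-1}+\dim H_p-2>\rho+\rho^{-1}+p-1,
\]
which gives \eqref{eq gap}. In particular $|q|<1$ and $|q|^n\|Q_n\|\to0$. Put $\beta=(1-q^2)^{-1}$. The sequence $|q|^nd_n=\beta(1-q^{2n+2})$ increases from $1$ to $\beta$.

\subsection{The link algebras}

Let $e_0,e_1$ be the standard basis of $\C^2$. The invariant vector of $SU_q(2)$ is $t=q\,e_0\otimes e_1-e_1\otimes e_0$. The space $H'_n\subset(\C^2)^{\otimes n}$ of spin $n/2$ has the orthonormal basis
\[
e^n_c=\begin{bmatrix}n\\c\end{bmatrix}^{-1/2}\sum q^{\operatorname{inv}(i)}e_{i_1}\otimes\dots\otimes e_{i_n}\qquad(0\leq c\leq n).
\]
Here the sum is over the words $i\in\{0,1\}^n$ with $c$ letters $1$, the exponent $\operatorname{inv}(i)$ counts the pairs formed by a $1$ and a later $0$, and the bracket is the Gaussian binomial coefficient in $q^2$. The modular matrix has eigenvalue $Q'_c=|q|^{n-2c}$ on $e^n_c$. We denote by $P'_n$ the projection onto $H'_n$. For $c\leq k$ we read off
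\begin{equation}\label{eq CG}
(e^m_0\otimes e^k_c\mid e^{m+k}_c)=\gamma,\qquad(e^k_c\otimes e^m_0\mid e^{m+k}_c)=q^{mc}\gamma,\qquad\gamma^2=\prod_{i=1}^c\frac{1-q^{2(k-c+i)}}{1-q^{2(m+k-c+i)}}.
\end{equation}
We have $0<\gamma\leq1$ and $1-\gamma^2\leq\beta q^{2(k-c)}$, so that
\begin{equation}\label{eq crystal}
\|e^{m+k}_c-e^m_0\otimes e^k_c\|\leq\sqrt{2\beta}\,|q|^{k-c}.
\end{equation}

By \cite[Theorem 3.9]{BDV06} there are a unital $C^*$-algebra $\cE$, a state $\omega$ and unitaries $Z^n\in B(H_n,H'_n)\otimes\cE$, with $Z^0=1$, such that
\begin{equation}\label{eq link}
Z^m_{13}Z^k_{23}(V\otimes1)=(V'\otimes1)Z^l,\qquad(\id\otimes\omega)(Z^n)=0\quad(n>0).
\end{equation}
The first identity holds for every intertwiner $V:H_l\to H_m\otimes H_k$, and $V'$ is its image under the equivalence. As for corepresentations, the matrix with entries $(Q'_c/Q_j)^{1/2}(Z^n_{cj})^*$ is equal to $Z^n$ up to scalar unitaries on both sides, the one on the left exchanging the lines of $e^n_c$ and $e^n_{n-c}$. The orthogonality relations hold too. In particular
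\begin{equation}\label{eq KMS}
\sum\nolimits_jQ_j^{-1}(Z^n_{cj})^*Z^n_{cj}=|q|^{2c-n},\qquad\omega(Z^n_{cj}\,y)=Q'_cQ_j\,\omega(y\,Z^n_{cj}).
\end{equation}
The inverse equivalence provides in the same way a $C^*$-algebra $\cD$, a state $\omega'$ and unitaries $Y^n\in B(H'_n,H_n)\otimes\cD$.

We use the notation
\[
Z^n_c(\xi)=\sum_j\xi_jZ^n_{cj}\quad(\xi\in H_n),\qquad Z^m_cZ^k_{c'}(\xi)=\sum_{i,j}\xi_{ij}Z^m_{ci}Z^k_{c'j}\quad(\xi\in H_m\otimes H_k).
\]
Let $\cE_n$ be the span of the coefficients of $Z^n$. Note that $Z^n_c(H_n)^*=Z^n_{n-c}(H_n)$.

\subsection{A transfer operator}

Consider the first row $S_m=(e_0^{m*}\otimes1)Z^m$ of $Z^m$, and put
\[
\cL_m(y)=|q|^m(\qTr_m\otimes\id)(S_m^*\,y\,S_m),\qquad\ell(y)=\limsup_{m\to\infty}\|\cL_m(y)\|\qquad(y\in\cE).
\]
The maps $\cL_m$ are completely positive, with norm at most $\beta$. So $\ell$ is a bounded seminorm on $\cE$, and $\ell(y^*)=\ell(y)$. For $\F O_F$, the link algebra was related to the boundary in \cite{VVV08}, and it was identified in \cite{HN24} with a Cuntz--Pimsner algebra whose generators are essentially the entries of $S_1$. This suggests regarding $\cL_m$ as an iterated transfer operator. We first show that it asymptotically satisfies the same KMS relation as $\omega$.

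\begin{lem}\label{lem cyclic}
Let $\Sigma:H_p\otimes H_k\to H_k\otimes H_p$ be $Q_p\otimes1$ followed by the flip. For $\xi\in H_p\otimes H_k$ and $0\leq c\leq k$, the elements $y=Z^p_0Z^k_c(\xi)$ and $y'=|q|^pZ^k_cZ^p_0(\Sigma\xi)$ satisfy $\omega(y)=\omega(y')$ and $\ell(y)=\ell(y')$.
\end{lem}

\begin{proof}
The first equality follows from \eqref{eq KMS}. Write $s_a=Z^p_{0a}$. For the second one it suffices to prove that, for $z\in\cE$,
\begin{equation}\label{eq asympt}
\|\cL_{p+m}(s_az)-|q|^pQ_a\cL_m(zs_a)\|\leq\beta^2|q|^m\|z\|.
\end{equation}
Put $n=p+m$ and $U=Z^p_{13}Z^m_{23}$, so that $UP_n=P'_nU$. Extend $S_n$ by zero to $H_p\otimes H_m$. As $e^n_0=e^p_0\otimes e^m_0$, we have $S_n=S_nP_n=(S_p)_{13}(S_m)_{23}$. Therefore
\[
S_p^*S_n=Z^{p*}(e^p_0e_0^{p*}\otimes e_0^{m*})P'_nU,\qquad(1\otimes S_m)P_n=Z^{p*}(1\otimes e_0^{m*})P'_nU.
\]
By \eqref{eq CG}, the vectors $P'_n(e^p_c\otimes e^m_0)$ with $c\geq1$ are pairwise orthogonal and have norm at most $|q|^m$. So these two operators differ by at most $|q|^m$, and
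\[
\|s_a^*S_n-(e_a^*\otimes S_m)P_n\|\leq|q|^m.
\]
Up to an error of $|q|^nd_pd_m|q|^m\|z\|\leq\beta^2|q|^m\|z\|$, the element $\cL_n(s_az)$ is thus equal to
\[
|q|^n(\qTr_p\otimes\qTr_m\otimes\id)\big(P_n(e_a\otimes S_m^*)\,z\,S_n\big).
\]
The scalar matrix $P_n$ commutes with $Q_p\otimes Q_m$, so it can be moved around the trace and absorbed by $S_n$. What remains is $|q|^nQ_a(\qTr_m\otimes\id)(S_m^*\,zs_a\,S_m)$. This proves \eqref{eq asympt}.
\end{proof}

\begin{prop}\label{prop mixing}
For every $r>0$, the seminorm $\ell$ vanishes on $\cE_r$.
\end{prop}

\begin{proof}
We argue by induction on $r$, so we assume that $\ell$ vanishes on $\cE_l$ for $0<l<r$. Taking adjoints, it suffices to treat the elements $Z^r_c(\xi)$ with $c\leq r/2$.

Suppose first that $c\leq r-p$, and take $\xi\in H_r\subset H_p\otimes H_{r-p}$. We apply Lemma~\ref{lem cyclic} with $k=r-p$. By \eqref{eq link} and \eqref{eq CG},
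\[
y=\gamma Z^r_c(\xi),\qquad y'\in|q|^pq^{pc}\gamma\,Z^r_c(P_r\Sigma\xi)+\sum\nolimits_{l<r}\cE_l.
\]
The component of $y'$ in $\cE_0$ is $\omega(y')=\omega(y)=0$. By the induction hypothesis we obtain
\[
\ell(Z^r_c(\xi))\leq|q|^p\,\ell(Z^r_c(P_r\Sigma\xi)).
\]
As $\|\Sigma\|=\|Q_p\|$, the finite number $\lambda=\sup_{\|\xi\|\leq1}\ell(Z^r_c(\xi))$ satisfies $\lambda\leq|q|^p\|Q_p\|\lambda$. By \eqref{eq gap}, $\lambda=0$.

The only case with $c\leq r/2$ and $c>r-p$ is $p=r=2$, $c=1$. Let $V:H_2\to H_2\otimes H_2$ be an isometric intertwiner. Then $V'$ is a multiple of $(P'_2\otimes P'_2)(1\otimes t\otimes1)$. Writing words for elementary tensors, we have
\[
(1\otimes t\otimes1)(01+q\,10)=q\,0011-0101+q^2\,1010-q\,1100.
\]
So the coefficients of $V'e^2_1$ on $e^2_0\otimes e^2_2$ and on $e^2_2\otimes e^2_0$ are $\gamma'$ and $-\gamma'$, for some $\gamma'\neq0$. Let $\mathcal K=H_4\oplus VH_2$ be the orthogonal complement of the invariant vector in $H_2\otimes H_2$. For $\xi=\xi_4+V\xi_2\in\mathcal K$, formulas \eqref{eq link} and \eqref{eq CG} give
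\[
Z^2_0Z^2_2(\xi)=\gamma Z^4_2(\xi_4)+\gamma'Z^2_1(\xi_2),\qquad Z^2_2Z^2_0(\xi)=q^4\gamma Z^4_2(\xi_4)-\gamma'Z^2_1(\xi_2).
\]
Thus $Z^2_2Z^2_0(\xi)=Z^2_0Z^2_2(\Theta\xi)$, where $\Theta=q^4\oplus(-1)$ is a contraction of $\mathcal K$.

Apply Lemma~\ref{lem cyclic} to $y=Z^2_0Z^2_2(\xi)$. Again $y'$ has no component in $\cE_0$, so $y'=q^2Z^2_0Z^2_2(\Theta P_{\mathcal K}\Sigma\xi)$. Since $q^2\|\Theta P_{\mathcal K}\Sigma\|<1$, we conclude as before that $\ell$ vanishes on $Z^2_0Z^2_2(\mathcal K)$. This space contains $Z^2_1(H_2)$.
\end{proof}

\subsection{The averaging estimate}

We now pass from the first row of $Z^n$ to the whole matrix. The index $c$ plays the role of the number of cancellations in a product of words. The first step below, which discards the values of $c$ close to $n$, is analogous to the estimate of large cancellations in the unique stationarity proofs of \cite[Section 7]{KKSV22} and \cite[Section 5]{ASV24}.

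\begin{lem}\label{lem Lambda}
For $y\in\cE$ define $\Lambda^y_n:B(H'_n)\to\cE$ by $\Lambda^y_n(T)=(\qtr_n\otimes\id)(Z^{n*}(T\otimes y)Z^n)$. Then $\limsup_n\|\Lambda^y_n\|_{cb}\leq\ell(y)$.
\end{lem}

\begin{proof}
We always have $\|\Lambda^y_n\|_{cb}\leq\|y\|$. Fix $m\in p\N$ and an integer $s\geq0$. For large $n$, put $k=n-m$ and let $\Pi$ be the projection onto the span of the vectors $e^n_c$ with $c\leq k-s$. By \eqref{eq KMS} and the inequality $d_n\geq|q|^{-n}$,
\[
\Lambda^1_n(1-\Pi)=\frac1{d_n}\sum_{c>k-s}\sum_jQ_j(Z^n_{cj})^*Z^n_{cj}\leq\|Q_n\|^2\sum_{c>k-s}q^{2c}\leq\beta\,\|Q_n\|^2q^{2(n-m-s)}.
\]
This tends to $0$ as $n\to\infty$. By the Cauchy--Schwarz inequality, the cb-distance between $\Lambda^y_n$ and $\Lambda^y_n(\Pi\,\cdot\,\Pi)$ is at most $2\|y\|\,\|\Lambda^1_n(1-\Pi)\|^{1/2}$, so it tends to $0$ as well.

Let $I:H'_n\to H'_k$ be the partial isometry with initial projection $\Pi$ such that $Ie^n_c=e^k_c$ for $c\leq k-s$. The differences in \eqref{eq crystal} are orthogonal for distinct $c$. Hence $\Pi$ and $I^*(e_0^{m*}\otimes1)$, as maps $H'_m\otimes H'_k\to H'_n$, differ by at most $\epsilon=\sqrt{2\beta}|q|^s$. Multiplying by $Z^m_{13}Z^k_{23}$, we get on $H_m\otimes H_k$
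\[
\|\Pi Z^nP_n-I^*(S_m)_{13}Z^k_{23}\|\leq\epsilon.
\]
Now
\[
\Lambda^y_n(\Pi T\Pi)=d_n^{-1}(\qTr_m\otimes\qTr_k\otimes\id)\big((\Pi Z^nP_n)^*(T\otimes y)(\Pi Z^nP_n)\big),
\]
and the functional $d_n^{-1}\qTr_m\otimes\qTr_k$ has norm $d_md_k/d_n\leq\beta$. Substitute the approximation and perform the trace over $H_m$ first. We find that $\Lambda^y_n(\Pi\,\cdot\,\Pi)$ is within $2\beta\epsilon\|y\|$, in cb-norm, of the map
\[
T\mapsto\frac{|q|^kd_k}{|q|^nd_n}\,\Lambda_k^{\cL_m(y)}(ITI^*).
\]
The scalar factor is at most $1$. Hence $\limsup_n\|\Lambda^y_n\|_{cb}\leq\|\cL_m(y)\|+2\beta\epsilon\|y\|$. Let $s\to\infty$ and then $m\to\infty$.
\end{proof}

\begin{prop}\label{prop cb}
Let $x\in\C[\G]$ with $h(x)=0$. The maps $B(H_n)\to\Cred$ given by
\[
\Gamma^x_n(T)=(\qtr_n\otimes\id)(u^{n*}(T\otimes x)u^n),\qquad\tilde\Gamma^x_n(T)=(\qtr'_n\otimes\id)(u^n(T\otimes x)u^{n*})
\]
tend to $0$ in cb-norm as $n\to\infty$.
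\end{prop}

\begin{proof}
The unitaries $Y^n_{12}Z^n_{13}\in B(H_n)\otimes\cD\otimes\cE$ satisfy the same relations with respect to intertwiners as the $u^n$. So $u^n\mapsto Y^n_{12}Z^n_{13}$ defines a $*$-homomorphism $\pi:\C[\G]\to\cD\otimes\cE$, and $(\omega'\otimes\omega)\pi=h$. By the GNS construction, $\pi(x)\mapsto x$ extends to a $*$-homomorphism from the closure of $\pi(\C[\G])$ onto $\Cred$. It thus suffices to estimate $\pi\circ\Gamma^x_n$.

We may assume that $x=u^r_{ab}$ with $r>0$. Then $\pi(x)=\sum_cY^r_{ac}\otimes Z^r_{cb}$ and, up to the flip of $\cD$ and $\cE$,
\[
\pi(\Gamma^x_n(T))=\sum\nolimits_c(\Lambda_n^{Z^r_{cb}}\otimes\id_\cD)\big(Y^{n*}(T\otimes Y^r_{ac})Y^n\big).
\]
By Lemma~\ref{lem Lambda} and Proposition~\ref{prop mixing}, $\|\Gamma^x_n\|_{cb}\to0$.

For $w=u^n$, the formulas $\hat R(w_{ab})=\bar w_{ba}$ and $Q_{\bar w}=Q_w^{-1}$ give
\[
\hat R(\Gamma^x_n(T))=(\qtr'_{\bar w}\otimes\id)\big(\bar w(T^{\mathrm t}\otimes\hat R(x))\bar w^*\big).
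\]
Composing a map with anti-isomorphisms on both sides does not change its cb-norm, and $\bar w\simeq u^n$. So $\|\tilde\Gamma_n^{\hat R(x)}\|_{cb}=\|\Gamma^x_n\|_{cb}$. As $\hat R$ permutes $\C[\G]\cap\ker h$, the second assertion follows.
\end{proof}

\begin{thm}\label{thm TL}
Let $\G$ be as in this section. Then $\|x*\qtr_n-h(x)1\|\to0$ for all $x\in\Cred$, so that $\G$ has the \PAPh. The Haar state is the only $\sigma$-KMS state of $\Cred$, and $\Cred''$ is a factor. Moreover $\G$ satisfies conditions (1)--(6) of Theorem~\ref{thm main}.
\end{thm}

\begin{proof}
We have $x*\qtr_n=\Gamma^x_n(1)$, and $x\mapsto x*\qtr_n$ is ucp. The first assertion thus follows from Proposition~\ref{prop cb} by density. By (C), $h$ is the only $\sigma$-KMS state. If $z\in\Cred''$ is a non-zero central projection, then $h(z\,\cdot\,)/h(z)$ is a $\sigma$-KMS state. It equals $h$, so $z=1$.

By Theorem~\ref{thm main}, it remains to check condition (3). Let $C$ be $\G$-simple and $\cR=C\rtimes_r\G$. The ucp maps
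\[
\Phi_n(y)=(\qtr'_n\otimes\id)(u^n(1\otimes y)u^{n*})
\]
preserve every ideal of $\cR$. Recall that the dual coaction is an injective $*$-homomorphism $\hat\alpha:\cR\to\Cred\otimes\cR$, with $\hat\alpha(c)=1\otimes c$ for $c\in C$ and $\hat\alpha(w_{ab})=\sum_jw_{aj}\otimes w_{jb}$. For $r>0$ and $c\in C$ we compute
\[
\hat\alpha\big(\Phi_n(u^r_{ab}c)\big)=\sum\nolimits_j(\tilde\Gamma_n^{u^r_{aj}}\otimes\id_\cR)\big(u^n(1\otimes u^r_{jb}c)u^{n*}\big).
\]
This tends to $0$ by Proposition~\ref{prop cb}. By density, $\|\Phi_n(y-E_0(y))\|\to0$ for all $y\in\cR$. If $\cJ$ is a non-zero closed ideal, Lemma~\ref{lem ideal} provides $y\in\cJ$ with $E_0(y)=1$. Then $\Phi_n(y)\in\cJ$ converges to $1$, so $\cJ=\cR$.
\end{proof}

In particular, for every $N\geq5$ the reduced $C^*$-algebra of $S_N^+$ is simple with a unique trace, and $L^\infty(S_N^+)$ is a $\mathrm{II}_1$ factor. The Gromov boundary of $\F O_F$ is an $\F O_F$-boundary for $N\geq3$ \cite{KKSV22}, so its reduced crossed product is simple for all such $F$.

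\end{document}
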